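\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[hidelinks]{hyperref}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\KK}{\mathbb K}
\newcommand{\FF}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\cB}{\mathcal B}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\sT}{\mathsf T}
\newcommand{\sw}{\mathsf w}
\newcommand{\1}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\lsim}{\lessapprox}
\newcommand{\nm}[2]{\big\|#1\big\|_{L^{#2}(\PP)}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\re}{Re}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
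\numberwithin{equation}{section}
\newcommand{\step}[1]{\par\medskip\noindent{\sc Step #1.}}
\title{The law of the iterated logarithm\\ for random multiplicative functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M(x)$ be the summatory function of a Rademacher or Steinhaus random multiplicative function. We prove that, almost surely,
\[
\limsup_{x\to\infty}\frac{|M(x)|}{\sqrt x(\log\log x)^{1/4}}
=\begin{cases}\sqrt{2V}&\text{(Rademacher)},\\ \sqrt V&\text{(Steinhaus)},\end{cases}
\]
where $V\in(0,\infty)$ is the critical chaos mass of the random Euler product. The cluster set is the whole interval or disc of this radius. This determines the exact almost sure order of $M(x)$ and proves a conjecture of Verreault. For the predictable quadratic variation $Q(x)$ of the Rademacher sum, we show that $V$ is both the limit in probability and the almost sure lower limit of $Q(x)\sqrt{\log\log x}/x$. The self-normalized law of Buraczewski and Iksanov follows as a corollary.
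\end{abstract}

\noindent\textit{Key words:} law of the iterated logarithm; random multiplicative functions; critical multiplicative chaos; predictable quadratic variation.

\smallskip
\noindent\textit{2020 Mathematics Subject Classification:} Primary: 60F15, 11K65; Secondary: 11N37, 60G42, 60G57.

\section{Introduction and main results}

Let $(\varepsilon_p)$ be independent random variables indexed by the primes. In the \emph{Rademacher model} they are uniform on $\{-1,1\}$, and $f(n)=\prod_{p\mid n}\varepsilon_p$ for squarefree $n$, while $f(n)=0$ otherwise. In the \emph{Steinhaus model} they are uniform on the unit circle, and $f$ is completely multiplicative with $f(p)=\varepsilon_p$. To treat the two together, let $(\KK,\nu)=(\RR,1)$ in the first model and $(\KK,\nu)=(\mathbb C,2)$ in the second. Denote by $P(n)$ the largest prime factor of $n$, with $P(1)=1$, and by $\log_j$ the $j$th iterate of the logarithm. Put
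\[
M(x)=\sum_{n\le x}f(n),\qquad
\Psi(u,y)=\sum_{n\le u,\ P(n)\le y}f(n),\qquad
b(x)=\sqrt x(\log_2x)^{1/4}.
\]
A cutoff written $p-$ admits the primes strictly smaller than $p$.

The search for a law of the iterated logarithm for $M(x)$ goes back to Wintner \cite{Wintner} and Erd\H os \cite{Bloom}. Buraczewski and Iksanov \cite[Theorem~1.1]{BI} recently found a self-normalized one. In the Rademacher model, let $a_p(x)=\Psi(x/p,p-)$ and $Q(x)=\sum_pa_p(x)^2$. They proved that, almost surely,
\begin{equation}\label{eq:BI}
\limsup_{x\to\infty}\frac{\pm M(x)}{\sqrt{2Q(x)\log_2x}}=1 .
\end{equation}
This does not give the order of $M(x)$, because the normalization is a random function whose almost sure size was unknown. In particular, \cite{BI} leaves open whether $\limsup|M(x)|/b(x)$ is finite. We compute this upper limit in both models, and recover \eqref{eq:BI} along the way.

\subsection{Main results}

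\subsubsection{The law of the iterated logarithm}

For integers $n\ge1$, put
\[
y_n=\exp(e^n),\qquad
\Pi_n=\frac6{\pi^2}\prod_{p\le y_n}\Big(1+\frac1p\Big)^{-1},\qquad
W_n=\Pi_n\int_1^\infty|\Psi(u,y_n)|^2\frac{\dd u}{u^2}.
\]
Note that $\Pi_n=(1+O(1/y_n))\prod_{p\le y_n}(1-1/p)\asymp e^{-n}$. By Plancherel's identity, $W_n$ is a normalized mean square of the truncated Euler product of $f$ on the critical line.

\begin{theorem}\label{thm:main}
In either model, $\sqrt n\,W_n$ converges in probability to a random variable $V$ with $0<V<\infty$ almost surely. Moreover, almost surely,
\[
\limsup_{x\to\infty}\frac{|M(x)|}{\sqrt x(\log_2x)^{1/4}}=\sqrt{\frac{2V}\nu},
\]
and the set of subsequential limits of $M(x)/b(x)$ as $x\to\infty$ is $\{\zeta\in\KK:|\zeta|\le\sqrt{2V/\nu}\}$.
\end{theorem}

In the Rademacher model, the upper and lower limits of $M(x)/b(x)$ are therefore $\pm\sqrt{2V}$. Thus the finite alternative in \cite[Proposition~1.5]{BI} is the true one. The question raised after that proposition has a negative answer: dividing by any further factor that tends to infinity gives the limit zero.

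In the Steinhaus model, Gorodetsky and Wong \cite[Corollary~1.2 and Theorem~1.3]{GW} showed that $\sqrt n\,W_n$ tends in probability to the random variance $V_\infty$ of their limit theorem. Hence $V=V_\infty$, and Theorem~\ref{thm:main} proves Verreault's conjecture \cite[Conjecture~1.4]{Verreault}.

\subsubsection{The predictable quadratic variation}

Our second result relates $V$ to the normalization in \eqref{eq:BI}.

\begin{theorem}\label{thm:clock}
In the Rademacher model, put $Z(x)=Q(x)\sqrt{\log_2x}/x$. Then $Z(x)\to V$ in probability, and
\[
\liminf_{x\to\infty}Z(x)=V\qquad\text{almost surely}.
\]
Almost surely, every point of $[-\sqrt{2V},\sqrt{2V}]\times\{V\}$ is a subsequential limit of $(M(x)/b(x),Z(x))$.
\end{theorem}

The quotient in \eqref{eq:BI} equals $\pm(M(x)/b(x))/\sqrt{2Z(x)}$. The two theorems thus give the main result of \cite{BI}, which is not used in their proofs.

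\begin{corollary}
Almost surely, \eqref{eq:BI} holds, and the quotient there has cluster set $[-1,1]$.
\end{corollary}

\subsection{Historical background}

\subsubsection{Almost sure bounds}

Harper \cite{HarperLarge} proved, in both models, that for each deterministic function $\omega(x)\to\infty$,
\begin{equation}\label{eq:Harper}
|M(x)|\ge b(x)/\omega(x)\quad\text{for arbitrarily large $x$, almost surely}.
\end{equation}
Table~\ref{tab:history} lists the recent upper bounds. Verreault's theorem allows somewhat smaller factors than the one shown. Durkan and Pearce-Crump \cite{DPC} also announce the bound $b(x)G(\log_3x)$ for nondecreasing $G$ with $\sum_hh/G(h)^2<\infty$. All these bounds exceed $b(x)\log_3x$.

\begin{table}[ht]
\centering\small
\begin{tabular}{@{}lll@{}}
\toprule
Work & Model & Bound for $|M(x)|/\sqrt x$\\
\midrule
Lau--Tenenbaum--Wu \cite{LTW} & R & $O((\log_2x)^{2+\varepsilon})$\\
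Caich \cite{Caich} & R, S & $O((\log_2x)^{3/4+\varepsilon})$\\
Durkan--Pearce-Crump \cite{DPC} & R, S & $O((\log_2x)^{1/4+\varepsilon})$\\
Verreault \cite{Verreault} & R, S & $O((\log_2x)^{1/4}(\log_3x)^{1+\varepsilon})$\\
Theorem~\ref{thm:main} & R, S & $(\sqrt{2V/\nu}+o(1))(\log_2x)^{1/4}$, attained\\
\bottomrule
\end{tabular}
\caption{Almost sure upper bounds (R: Rademacher, S: Steinhaus).}\label{tab:history}
\end{table}

\subsubsection{Critical chaos}

Harper \cite{HarperLow} discovered the link with critical multiplicative chaos and showed that $\E|M(x)|\asymp\sqrt x(\log_2x)^{-1/4}$. The sequence $W_n$ is an analogue of the critical additive martingale of a branching random walk. A\"id\'ekon and Shi \cite{AS} proved that this martingale, multiplied by $\sqrt n$, converges in probability but has infinite upper limit almost surely; see also Hu \cite{Hu}. One should therefore expect $Z(x)$ to be unbounded, although we neither prove nor use this. If so, no bound for the total quadratic variation can give $M(x)=O(b(x))$ by itself.

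The main idea of this paper is that the excess quadratic variation does not produce large values of $M(x)$. It is carried by a few very short intervals on the critical line, and it decays soon after it appears. While it lasts, the modulus of the contribution of such an interval varies too slowly with $x$ to gain the factor $\sqrt{\log_2x}$ of the iterated logarithm.

\subsubsection{Methods taken from earlier work}

The martingale indexed by the largest prime factor is due to Harper \cite{HarperLimit} and was applied to almost sure bounds by Caich \cite{Caich}. Lemma~\ref{lem:interp} is the interpolation argument of \cite{LTW}, in the vector form of \cite{BI}. Lemma~\ref{lem:crude} is a version of the conditional moment bounds of \cite{DPC,Verreault}. Coefficients are frozen in thin prime layers in \cite{BI} and in \cite{GW}, where the device is credited to Najnudel, Paquette, Simm and Vu. The construction of $V$ follows the barrier method of \cite{AS,BM}, with the change of measure used in \cite{HarperLow}.

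In the lower bound, covariances are read as Fourier coefficients of a chaos density, as in \cite{HarperLarge}. For related decay results on Gaussian critical chaos, see \cite{AH,CCFG,Wong}. We also use the Hal\'asz--Montgomery duality argument and the truncated second moment method.

\subsection{Notation and organization of the proof}

Let $\FF_y=\sigma(\varepsilon_p:p\le y)$ and $\GG_k=\FF_{y_k}$. A family $(c_p)$ is \emph{predictable} if each $c_p$ is $\FF_{p-}$-measurable. We write $\|\cdot\|_r$ for the norm of $L^r(\RR)$ and $\|\cdot\|$ for that of $\ell^2$. The Fourier transform is $\widehat g(t)=\int g(u)e^{-itu}\dd u$, and $g[E]$ is the function with transform $\1_E\widehat g$. Let $\cB_R$ be the space of continuous $g\in L^2(\RR)$ with $\widehat g$ supported in $[-R,R]$. For such $g$,
\begin{equation}\label{eq:bernstein}
\|g\|_\infty^2\le R\|g\|_2^2,\qquad \|g'\|_2\le R\|g\|_2 .
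\end{equation}
We work on the logarithmic scale, with
\[
m(T)=e^{-T/2}M(e^T),\qquad g_y(u)=e^{-u/2}\Psi(e^u,y).
\]
Then $W_n=\Pi_n\|g_{y_n}\|_2^2$, and $(\frac12+it)\widehat g_y(t)=\sum_{P(n)\le y}f(n)n^{-1/2-it}$ is a nonvanishing Euler product. The variables $f(n)$ are orthogonal. They also satisfy the hypercontractive inequality (\cite{Bonami}; see \cite[Lemma~3.1]{Caich}): for integers $r\ge1$ and finitely supported $(c_n)$,
\begin{equation}\label{eq:hyper}
\nm{\textstyle\sum_nc_nf(n)}{2r}^2\le\sum_nd_{2r-1}(n)|c_n|^2,
\end{equation}
where $d_k$ is the $k$-fold divisor function.

Section~\ref{sec:nt} contains the arithmetic input. Section~\ref{sec:setup} introduces the frequency decomposition and states the auxiliary estimates, most of which are proved in the appendices. The upper and lower bounds in Theorem~\ref{thm:main} occupy Sections~\ref{sec:upper} and~\ref{sec:lower}. Theorem~\ref{thm:clock} is proved in Section~\ref{sec:clock}.

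\section{Number-theoretic estimates}\label{sec:nt}

In this section $y$ is large and $c>0$ is absolute. The prime number theorem \cite[Theorem~6.9]{MV} and partial summation give, for $z>y$ and $\psi\in C^1(\RR)$,
\begin{equation}\label{eq:pnt}
\sum_{y<p\le z}\frac{\psi(\log p)}p=\int_{\log y}^{\log z}\psi(s)\frac{\dd s}s
+O\big(e^{-c\sqrt{\log y}}(\|\psi\|_\infty+\|\psi'\|_\infty)\big).
\end{equation}

\begin{lemma}\label{lem:sample}
Let $1\le R\le\sqrt y$ and $k_R(u)=R(1+R|u|)^{-2}$. Uniformly in $v\in\RR$,
\begin{equation}\label{eq:kernel}
\sum_{p>y}\frac{k_R(v\pm\log p)}p\ll\frac1{\log y}.
\end{equation}
Every $g\in\cB_R$ satisfies $|g|^2\ll k_R*|g|^2$. Consequently, if $h_p\in\cB_R$ and $|h_p|\le h^*$ for all $p$, then
\begin{equation}\label{eq:sample}
\sup_{T\in\RR}\sum_{p>y}\frac{|h_p(T\pm\log p)|^2}p\ll\frac{\|h^*\|_2^2}{\log y}.
\end{equation}
\end{lemma}

\begin{proof}
By the Brun--Titchmarsh inequality \cite[Chapter~3]{MV}, the primes $p>y$ with $\log p$ in a given interval of length $1/R$ have reciprocal sum $O(1/(R\log y))$. Summing over such intervals gives \eqref{eq:kernel}. Next, $g$ is its own convolution with $R\varphi(R\,\cdot)$, where $\varphi$ is a Schwartz function with $\widehat\varphi=1$ on $[-1,1]$. The pointwise bound follows by Cauchy--Schwarz.
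\end{proof}

\begin{lemma}\label{lem:rough}
Let $u\ge5$, $1\le R\le\sqrt y$ and $g\in\cB_R$. Let $J\subset[u\log y,\infty)$ be an interval. If $a$ runs over the squarefree integers with no prime factor up to $y$, then, uniformly in $T$,
\[
\sum_{\log a\in J}\frac{|g(T-\log a)|^2}a
=\prod_{p\le y}\Big(1-\frac1p\Big)\Big(\int_J|g(T-s)|^2\dd s+O\big((e^{-cu}+y^{-1/2})\|g\|_2^2\big)\Big).
\]
\end{lemma}

\begin{proof}
For $A\ge y^u$, the interval $(A,Ae^{1/y}]$ has length $H\ge y^{u-1}$. By the fundamental lemma of the sieve \cite[Theorem~2.5]{HR}, it contains $H\prod_{p\le y}(1-1/p)(1+O(e^{-cu}))$ integers with no prime factor up to $y$. At most $O(H/y+\sqrt A)=O(H/y)$ of them fail to be squarefree. Now cut $J$ into pieces of length $1/y$. By \eqref{eq:bernstein}, the supremum and the total variation of $|g|^2$ are $O(R\|g\|_2^2)$. Replacing $|g|^2$ by its mean on each piece, and discarding an incomplete piece, is therefore within the stated error.
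\end{proof}

\begin{lemma}\label{lem:rankin}
We have $\E|g_y(u)|^2\ll e^{-u/\log y}\log y$ and $\E\int e^{u/\log y}|g_y(u)|^2\dd u\ll\log y$. The same bounds hold if a deterministic set of integers is omitted from the sum defining $g_y$.
\end{lemma}

\begin{proof}
By orthogonality, $\E|g_y(u)|^2\le e^{-u}\#\{n\le e^u:P(n)\le y\}$. Both claims then follow from Rankin's bound $\sum_{P(n)\le y}n^{-1+1/\log y}\ll\log y$.
\end{proof}

\section{The frequency decomposition}\label{sec:setup}

Let $N$ be a large integer. The objects defined below depend on $N$, and they describe $M(x)$ when $\log_2x$ lies roughly between $N$ and $2N$. The notation $A\lsim B$ means $A\ll(\log N)^CB$. Here both constants may depend on the order of a moment, which is always fixed. Put
\[
k_*=\lceil\log^2N\rceil,\qquad y_*=y_{k_*},\qquad
\Theta=\{t:N^{-10}\le|t|\le N^{10}\},\qquad \cB=\cB_{N^{10}}.
\]
For $y\le z$, let
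\[
\sT_{y,z}g(u)=\sum_a\frac{f(a)}{\sqrt a}\,g(u-\log a),
\]
where $a$ runs over the squarefree products of primes in $(y,z]$, including $a=1$. This operator multiplies $\widehat g$ by
\[
F_{y,z}(t)=\prod_{y<p\le z}(1+\varepsilon_pp^{-1/2-it}).
\]
For $z\ge y_*$, put $\widetilde g_z=\sT_{y_*,z}g_{y_*}$. In the Rademacher model $\widetilde g_z=g_z$. In the Steinhaus model we have removed the multiples of $p^2$ for $p>y_*$. For $k\ge k_*$, define
\[
G_k=\widetilde g_{y_k}[\Theta],\qquad
\rho_k=\frac{\Pi_k}{2\pi}|\widehat G_k|^2,\qquad
w_k=\int\rho_k,\qquad
S_k(t)=k-\log\rho_k(t)\quad(t\in\Theta).
\]

\subsection{The densities and the constant $V$}

We have $\rho_k=\rho_{k-1}e^{\Lambda_k}$, where
\[
\Lambda_k(t)=\sum_{y_{k-1}<p\le y_k}\log(1+\xi_p(t)),\qquad
\xi_p(t)=\frac{2\sqrt p}{p+1}\re(\varepsilon_pp^{-it}).
\]
Thus $\rho_k(t)$ and $w_k$ are $(\GG_k)$-martingales, and $\E w_k\ll1$. Let $\PP_t$ have density $\prod_{y_*<p\le y_{3N}}(1+\xi_p(t))$ with respect to $\PP$. The $\varepsilon_p$ remain independent under $\PP_t$. If $k_*\le j\le n\le3N$ and $\Xi\ge0$ is $\GG_n$-measurable, then
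\begin{equation}\label{eq:tilt}
\E[\rho_n(t)\Xi\mid\GG_j]=\rho_j(t)\,\E_t[\Xi\mid\GG_j].
\end{equation}

\begin{lemma}\label{lem:walk}
Let $t\in\Theta$. Under $\PP_t$, each increment $S_k(t)-S_{k-1}(t)$, $k_*<k\le3N$, is within $L^1$-Wasserstein distance $O(N^{-100})$ of $\mathcal N(0,2)$. If $\mathcal N$ is standard normal, then, uniformly for $k_*\le j<n\le3N$ and $s\in\RR$,
\[
\PP_t\Big(\min_{j\le k\le n}\big(S_k(t)-S_j(t)\big)\ge-s\Big)
=\PP\Big(|\mathcal N|\le\frac{s^+}{\sqrt{2(n-j)}}\Big)+O\Big(\frac{\log N}{\sqrt{n-j}}\Big).
\]
\end{lemma}

\begin{proof}
The increment is $1-\Lambda_k(t)$. Under $\PP_t$, the variable $\log(1+\xi_p)$ is $O(p^{-1/2})$, with mean $\frac12\E\xi_p^2+O(p^{-3/2})$ and variance $\E\xi_p^2+O(p^{-3/2})$. Moreover,
\[
\E\xi_p^2=\frac2p\big(1+(2-\nu)\cos(2t\log p)\big)+O(p^{-2}).
\]
By \eqref{eq:pnt}, the sum of these terms over $y_{k-1}<p\le y_k$ is $2+O(N^{10}e^{-k})$. The $L^1$ Berry--Esseen theorem \cite[Chapter~4]{CGS} bounds the Wasserstein distance from a sum of independent variables to the normal law with the same mean and variance. The bound is a constant times the sum of the third absolute central moments, divided by the variance. Here it is $O(y_*^{-1/2})$, which proves the first claim.

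We may therefore couple the walk with a Brownian motion of variance $2$. Outside an event of probability $O(N^{-10})$, the two differ by at most $1$ at integer times, and the Brownian motion oscillates by at most $\log N$ on each unit interval. The reflection principle gives the second claim.
\end{proof}

\begin{lemma}\label{lem:variance}
Let $k>k_*$ and $0\le h\in L^2(\Theta)$. Let $\Phi(t,s)$ be deterministic, real, and twice continuously differentiable in $s$, with $|\partial_s^i\Phi(t,s)|\le h(t)e^s$ for $i=0,1,2$. Then
\[
\Var\int_\Theta\Phi(t,\Lambda_k(t))\dd t\ll e^{-k}\|h\|_2^2.
\]
\end{lemma}

\begin{proof}
By the Efron--Stein inequality \cite[Theorem~3.1]{BLM}, the variance is at most the sum over $p$ of the mean squared changes caused by replacing $\varepsilon_p$ with an independent copy $\varepsilon_p'$. This replacement changes $\Lambda_k(t)$ by $2p^{-1/2}\re((\varepsilon_p'-\varepsilon_p)p^{-it})+O(1/p)$. It thus changes the integral by at most
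\[
4p^{-1/2}|A(\log p)|+O\big(p^{-1}\|he^{\Lambda_k}\|_1\big),\qquad
A(v)=\int_\Theta\partial_s\Phi(t,\Lambda_k(t))e^{-itv}\dd t.
\]
Since $A\in\cB$, \eqref{eq:sample} and Plancherel's identity bound the sum of the squares by $O((e^{-k}+N^{10}/y_{k-1})\|he^{\Lambda_k}\|_2^2)$. Finally, $\E e^{2\Lambda_k(t)}\le\prod_{y_{k-1}<p\le y_k}(1+4/p)\ll1$.
\end{proof}

Let $\mathcal I_k$ be the partition of $\RR$ into the intervals $[je^{-k},(j+1)e^{-k})$. The next two propositions are proved in Appendix~\ref{app:V}.

\begin{proposition}\label{prop:regular}
There is an event $\cR_N$ with $\PP(\cR_N^c)\ll N^{-2}$ on which, for all $k_*\le k\le2N$,
\begin{gather}
|W_k-w_k|\le N^{-2},\qquad
\Pi_k\int_{u\notin[0,e^k\log^2N]}|G_k(u)|^2\dd u\le N^{-4},\label{eq:local}\\
\sum_{I\in\mathcal I_k}\sup_I\rho_k\le4(\log N)^4e^k(w_k+N^{-2}),\qquad
\inf_\Theta S_k\ge-3\log N.\label{eq:barrier}
\end{gather}
\end{proposition}

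Put $k_0=\lfloor N^{1/4}\rfloor$ and, for $n\ge k_0$,
\[
\Theta_n=\Big\{t\in\Theta:\min_{k_0\le k\le n}S_k(t)\ge60\log N\Big\},\qquad
w_n^\circ=\int_{\Theta_n}\rho_n.
\]

\begin{proposition}\label{prop:V}
There is a finite random variable $V\ge0$, not depending on $N$, such that, with probability $1-O(N^{-1/40})$,
\[
|\sqrt N\,W_N-V|+\max_{N\le n\le2N}|\sqrt n\,w_n^\circ-V|\ll N^{-1/40}.
\]
\end{proposition}

\subsection{The last prime layers}

Put $L=\lceil2\log_2N\rceil$, so that $e^L\ge\log^2N$ and $e^L\lsim1$. For $N\le n\le2N$, write
\[
y=y_n,\qquad z=y_{n+L},\qquad z'=y_{n+3L},\qquad \cJ_n=[e^{n+2L},e^{n+3L}].
\]
For $g\in\cB$ and $T\in\RR$, define
\begin{gather*}
v_T(g)=\big(p^{-1/2}\,\sT_{y,p-}g(T-\log p)\big)_{z<p\le z'},\qquad
\Gamma_g(T)=\|v_T(g)\|^2,\\
X_g(T)=\sT_{y,z'}g(T)-\sT_{y,z}g(T)=\sum_{z<p\le z'}\varepsilon_p\,v_T(g)_p .
\end{gather*}
The value of $n$ will be clear from the context. The maps $g\mapsto v_T(g)$ and $g\mapsto X_g$ are linear and independent of $\GG_n$. Hence statements about deterministic $g$ apply conditionally to $\GG_n$-measurable $g$. Put $\sw(g)=\Pi_n\|g\|_2^2$ and $\kappa(g)=e^{-3n}\|\widehat g\|_4^4$. Then
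\[
\sw(G_n[E])=\int_E\rho_n,\qquad
\kappa(G_n[E])\asymp e^{-n}\int_E\rho_n^2=\int_Ee^{-S_n}\rho_n\qquad(E\subset\Theta).
\]

Our grid is $\cT=\{T_i:i\ge1\}$, where $T_i=i^{1/100}$. It contains the positive integers. The next two results are proved in Appendix~\ref{app:reduction}.

\begin{lemma}\label{lem:interp}
Put $x_i=e^{T_i}$. Almost surely, for all large $i$ and all $x\in[x_i,x_{i+1}]$, we have $|M(x)-M(x_i)|\le\sqrt{x_i}/T_i$. In the Rademacher model, the same bound holds for $|\sqrt{Q(x)}-\sqrt{Q(x_i)}|$.
\end{lemma}

\begin{proposition}\label{prop:reduction}
With probability $1-O(N^{-2})$, for all $N\le n\le2N$ and $T\in\cT\cap\cJ_n$,
\[
|m(T)-X_{G_n}(T)|\le2
\]
and, in the Rademacher model, $\big|\sqrt{e^{-T}Q(e^T)}-\sqrt{\Gamma_{G_n}(T)}\big|\le2/N$.
\end{proposition}

The last estimate, proved in Appendix~\ref{app:bracket}, says that $\Gamma_g$ is close to $\sw(g)$ when $\widehat g$ is spread out.

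\begin{proposition}\label{prop:bracket}
Let $N\le n\le2N$. Let $g,h\in\cB$ be deterministic, with bounded Fourier transforms and $\sw(g),\sw(h)\le N^{-1/2}(\log N)^4$.
\begin{itemize}
\item[(a)] For every real $T$, $\E\Gamma_g(T)\le\sw(g)+N^{-4}$. For $T\in\cJ_n$,
\[
\E\Gamma_g(T)\ge\Pi_n\int_0^{e^n\log^2N}|g(u)|^2\dd u-N^{-4}.
\]
\item[(b)] With $C(T)=\langle v_T(g),v_T(h)\rangle$,
\[
\PP\Big(\sup_{T\in\RR}|C(T)-\E C(T)|>N^{-0.501}\Big)\ll N^{-2}+N^{1.2}\sqrt{\kappa(g)\kappa(h)}.
\]
\item[(c)] If $\sw(g)\le N^{-0.51}$, then $\|\Gamma_g\|_\infty\le N^{-0.505}$ and $\|X_g\|_\infty\le N^{0.249}$ with probability $1-O(N^{-2})$.
\end{itemize}
\end{proposition}

\section{Proof of the upper bound}\label{sec:upper}

We begin with three martingale inequalities. They do not rely on the results stated in Section~\ref{sec:setup}. In the first two, $p$ runs over a finite deterministic set, $0<\eta<1$, and $s,\sigma>0$.

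\begin{lemma}\label{lem:exp}
If $(c_p)$ is complex and predictable, then
\[
\PP\Big(\Big|\sum_p\varepsilon_pc_p\Big|>s\sigma,\ \sum_p|c_p|^2\le\sigma^2\Big)\ll_\eta e^{-(1-\eta)\nu s^2/2}.
\]
\end{lemma}

\begin{proof}
For complex $a$ we have $\E e^{\re(\varepsilon_pa)}\le e^{|a|^2/(2\nu)}$. The resulting exponential supermartingale gives the bound $e^{-\nu s^2/2}$ for the projection of the sum in any fixed direction. Now take a union bound over $O_\eta(1)$ equally spaced directions.
\end{proof}

The next lemma shows that the cost of a supremum is governed by the width of the spectrum.

\begin{lemma}\label{lem:sup}
Let $(c_p(\cdot))$ be predictable continuous functions in $L^2(\RR)$ whose Fourier transforms are supported in a bounded deterministic interval $I$. Put $X_Y=\sum_{p\le Y}\varepsilon_pc_p$ and $\Gamma=\sum_p|c_p|^2$. Then
\[
\PP\Big(\max_Y\|X_Y\|_\infty>s\sigma,\ \|\Gamma\|_\infty\le\sigma^2\Big)
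\ll_\eta\Big(1+\frac{|I|\,\E\|\Gamma\|_1}{\sigma^2}\Big)e^{-(1-\eta)\nu s^2/2}.
\]
\end{lemma}

\begin{proof}
We may assume that $\sigma=1$ and that $s$ is large in terms of $\eta$. Replace $c_p$ by zero from the first $p$ for which $\|\sum_{q\le p}|c_q|^2\|_\infty>1$ or $\|X_{p-}\|_\infty>s$. This preserves the hypotheses and makes $\Gamma\le1$. If $X$ is the new terminal sum, it suffices to bound $\PP(\|X\|_\infty>s)$.

Put $\delta=\eta/10$ and fix $T$. By Doob's inequality, $|X_Y(T)|$ exceeds $1$ for some $Y$ with probability at most $\E\Gamma(T)$. At the first such $Y$ it is at most $2$. Applying Lemma~\ref{lem:exp} conditionally to the remaining terms, we get
\[
\PP\big(|X(T)|>(1-\delta)s\big)\ll_\eta\E\Gamma(T)\,e^{-(1-\delta)\nu((1-\delta)s-2)^2/2}
\le\E\Gamma(T)\,e^{-(1-\eta)\nu s^2/2}.
\]
By Bernstein's inequality for functions of exponential type, $|X|$ is Lipschitz with constant $|I|\,\|X\|_\infty$. So if $\|X\|_\infty>s$, the set where $|X|>(1-\delta)s$ has measure at least $\delta/|I|$. Integrate the last display over $T$ and apply Markov's inequality.
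\end{proof}

\begin{lemma}\label{lem:crude}
Let $j\ge k_*$ and $k,r\ge1$ be integers, and let $g\in\cB$ be deterministic. Put $\Gamma(T)=\sum_{y_j<p\le y_{j+k}}p^{-1}|\sT_{y_j,p-}g(T-\log p)|^2$. Then
\[
\nm{\|\Gamma\|_\infty}{r}\ll_rke^{(2r-2)k}\,\Pi_j\|g\|_2^2,\qquad
\E\|\Gamma\|_1\ll e^k\|g\|_2^2.
\]
\end{lemma}

\begin{proof}
For $i>j$, \eqref{eq:hyper} gives
\begin{equation}\label{eq:hyperT}
\int\nm{\sT_{y_j,y_i}g(u)}{2r}^2\dd u\le\prod_{y_j<p\le y_i}\Big(1+\frac{2r-1}p\Big)\|g\|_2^2\ll_re^{(2r-1)(i-j)}\|g\|_2^2.
\end{equation}
By \eqref{eq:sample}, the primes in $(y_{i-1},y_i]$ contribute $O(e^{-i}\int\max_{y_j\le Y\le y_i}|\sT_{y_j,Y}g(u)|^2\dd u)$ to $\|\Gamma\|_\infty$. Apply the inequalities of Minkowski and Doob, then \eqref{eq:hyperT}, and sum over $i$. The second bound follows from $\E\Gamma(T)\le\E|\sT_{y_j,y_{j+k}}g(T)|^2$ and \eqref{eq:hyperT} with $r=1$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:main}]
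Let $V$ be as in Proposition~\ref{prop:V}, so that $\sqrt n\,W_n\to V$ in probability. Fix $0<\eta<1/3$, and let $N$ run through the values $\lfloor(1+\eta)^j\rfloor$. We say that a property holds \emph{eventually} if, almost surely, it holds for all large $N$ of this form. By the Borel--Cantelli lemma, a failure probability $O((\log N)^{-2})$ suffices. Thus $\cR_N$ and the conclusion of Proposition~\ref{prop:reduction} hold eventually, and $\sqrt N\,w_N\to V$ almost surely.

In Steps~1--4, probabilities and expectations are conditional on $\GG_N$, and we assume that $w_N\le N^{-1/2}\log N$, which holds eventually. By the maximal inequality for the martingale $(w_k)$, eventually
\begin{equation}\label{eq:maxw}
\max_{N\le k\le2N}w_k\le N^{-1/2}(\log N)^3.
\end{equation}
We stop a frequency when its density becomes too large. Put
\[
\tau(t)=\min\{k\ge N:S_k(t)<\log N\},\qquad
E_k=\{t\in\Theta:\tau(t)=k\},\qquad \mu_k=\int_{E_k}\rho_k.
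\]
With $H=\lfloor N^{1/25}\rfloor$ and $N\le n\le2N$, write
\begin{equation}\label{eq:split}
G_n=G_n[\tau>n]+G_n[\tau\le n-H]+G_n[n-H<\tau\le n].
\end{equation}
The first term gives the constant. The second has small energy. The third may have large energy, but its spectrum is narrow.

\step1 \emph{The mass that has not been stopped.}
The process $A_n=\int\rho_{n\wedge\tau(t)}(t)\dd t$ is a martingale with $A_N=w_N$. In particular,
\begin{equation}\label{eq:killed}
\E\sum_{N\le k\le2N}\mu_k\le w_N.
\end{equation}
Put $\kappa_k=e^{-k}\int_{\tau>k}\rho_k^2$. We claim that
\begin{equation}\label{eq:green}
\E\sum_{N\le k\le2N}\kappa_k\ll w_N/N\lsim N^{-3/2}.
\end{equation}
The exponential of an $\mathcal N(0,2)$ variable has mean $e>2$. By Lemma~\ref{lem:walk}, there is therefore an absolute $C_0\ge1$ with $\E_t\min\{e^{S_k-S_{k+1}},C_0\}\ge2$. Let $\psi(s)=\min\{Ne^{-s},C_0\}$. If $\tau(t)>k$, then $\psi(S_k)=Ne^{-S_k}\le1$, and so $\E_t[\psi(S_{k+1})-\psi(S_k)\mid\GG_k]\ge\psi(S_k)$. Summing over $k$ gives
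\[
\E_t\sum_{N\le k\le2N}Ne^{-S_k(t)}\1_{\{\tau(t)>k\}}\le C_0.
\]
Multiply by $\rho_N(t)$, integrate, and use \eqref{eq:tilt}. This proves \eqref{eq:green}.

Lemma~\ref{lem:variance}, with $\Phi(t,s)=\1_{\{\tau(t)>k\}}\rho_k(t)e^s$, gives $\Var(A_{k+1}\mid\GG_k)\ll\kappa_k$. By Doob's inequality and \eqref{eq:green}, $\PP(\max_{n\le2N}|A_n-w_N|>N^{-2/3})\lsim N^{-1/6}$. Hence, eventually, for all $N\le n\le2N$,
\begin{equation}\label{eq:alive}
\int_{\tau>n}\rho_n\le w_N+N^{-2/3}.
\end{equation}

\step2 \emph{The first term.}
Let $g=G_n[\tau>n]$ and $\sigma^2=w_N+2N^{-0.501}$. On the $\GG_n$-measurable event \eqref{eq:alive}, Proposition~\ref{prop:bracket}(a),(b) give
\[
\PP(\|\Gamma_g\|_\infty>\sigma^2\mid\GG_n)\ll N^{-2}+N^{1.2}\kappa_n.
\]
By \eqref{eq:green}, the expected sum of these bounds over $n$ is $\lsim N^{-0.3}$. On the same event, apply Lemma~\ref{lem:sup} conditionally on $\GG_n$, with $|I|=2N^{10}$ and $s^2=2(1+3\eta)n/\nu$. Lemma~\ref{lem:crude} gives $\E[\|\Gamma_g\|_1\mid\GG_n]\lsim e^n\sigma^2$. As $(1-\eta)(1+3\eta)\ge1+\eta$, the resulting probability is $O_\eta(N^{11}e^{-\eta n})$. Thus, eventually, for all $N\le n\le2N$,
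\begin{equation}\label{eq:first}
\|X_{G_n[\tau>n]}\|_\infty^2\le\frac{2(1+3\eta)n}\nu\,(w_N+2N^{-0.501}).
\end{equation}

\step3 \emph{The second term.}
Let $E_k'$ be the set of $t\in E_k$ with $\min_{k\le i\le k+H}S_i(t)\ge-3\log N$, and put
\[
D_n=\sum_{N\le k\le n-H}\int_{E_k'}\rho_n.
\]
Since $E_k'$ is determined by $\GG_{k+H}$, this is a nonnegative submartingale. On $E_k$ we have $S_k<\log N$. Hence \eqref{eq:tilt}, Lemma~\ref{lem:walk} and \eqref{eq:killed} give
\[
\E D_{2N}\ll\frac{\log N}{\sqrt H}\,\E\sum_{N\le k\le2N}\mu_k\lsim N^{-0.52}.
\]
By Doob's inequality, eventually $\max_{n\le2N}D_n\le N^{-0.51}$. On $\cR_N$, \eqref{eq:barrier} shows that $D_n=\sw(G_n[\tau\le n-H])$. By Proposition~\ref{prop:bracket}(c), eventually, for all $N\le n\le2N$,
\begin{equation}\label{eq:second}
\|X_{G_n[\tau\le n-H]}\|_\infty\le N^{0.249}.
\end{equation}

\step4 \emph{The third term.}
For $N\le k\le2N$ and $I\in\mathcal I_k$, put
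\[
g_{k,I}=G_k[E_k\cap I],\qquad \mu_{k,I}=\int_{E_k\cap I}\rho_k,\qquad
U_{k,I}=\max_{y_k\le Y\le y_{k+2H}}\|\sT_{y_k,Y}g_{k,I}\|_\infty,
\]
and let $U_k=\sum_IU_{k,I}$. Since $3L\le H$, the third term of \eqref{eq:split} satisfies
\begin{equation}\label{eq:thirdU}
\|X_{G_n[n-H<\tau\le n]}\|_\infty\le2H\max_{N\le k\le2N}U_k.
\end{equation}

Condition on $\GG_k$, and fix $I$ with $\mu=\mu_{k,I}>0$. We have $\|g_{k,I}\|_\infty^2\le|I|\,\|g_{k,I}\|_2^2\ll\mu$. Let $\Gamma$ be the function of Lemma~\ref{lem:crude} formed with $g_{k,I}$ and the primes in $(y_k,y_{k+2H}]$. Then $\E\|\Gamma\|_\infty\ll H\mu$ and $|I|\,\E\|\Gamma\|_1\ll e^{2H}\mu$. For $\lambda\ge1$, apply Lemma~\ref{lem:sup} with $1/2$ in place of $\eta$, $\sigma^2=\lambda^2H\mu$ and $s^2=8(H+\log\lambda)$. Together with Markov's inequality, it gives
\[
\PP\Big(U_{k,I}>C\sqrt\mu+\lambda\sqrt{8H(H+\log\lambda)\mu}\ \Big|\ \GG_k\Big)\ll\lambda^{-2}.
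\]
With $q=5/3$, it follows that $\E[U_{k,I}^q\mid\GG_k]^{1/q}\ll H\sqrt{\mu_{k,I}}$. Let $J_k$ be the number of $I$ with $\mu_{k,I}>0$. By the inequalities of Minkowski and Cauchy--Schwarz,
\[
\E[U_k^q\mid\GG_k]^{1/q}\ll H\sqrt{J_k\mu_k}.
\]

Every interval counted by $J_k$ has $\sup_I\rho_k>e^k/N$. By \eqref{eq:barrier} and \eqref{eq:maxw}, eventually $\max_kJ_k\le N^{0.52}$. On the other hand, H\"older's inequality and \eqref{eq:killed} give
\[
\Big(\E\sum_{N\le k\le2N}U_k^q\1_{\{J_k\le N^{0.52}\}}\Big)^{1/q}
\ll HN^{0.26}N^{1/q-1/2}\sqrt{w_N}\lsim N^{0.15}.
\]
So eventually $\max_kU_k\le N^{0.16}$, and the right side of \eqref{eq:thirdU} is at most $2N^{0.2}$.

\step5 \emph{Conclusion.}
Combine Proposition~\ref{prop:reduction} with \eqref{eq:first}, \eqref{eq:second} and Step~4. Almost surely, uniformly for $N\le n\le(1+2\eta)N$ and $T\in\cT\cap\cJ_n$,
\[
|m(T)|\le\Big((1+3\eta)\sqrt{2V/\nu}+o(1)\Big)N^{1/4}.
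\]
Here $N\le\log T$. As $N$ and $n$ vary, the intervals $\cJ_n$ cover all large real numbers. Lemma~\ref{lem:interp} extends the bound from $\cT$ to all large $T$. Letting $\eta\downarrow0$ along a sequence gives $\limsup|M(x)|/b(x)\le\sqrt{2V/\nu}$ almost surely.
\end{proof}

\begin{corollary}\label{cor:positive}
Almost surely, $V>0$.
\end{corollary}

\begin{proof}
On $\{V=0\}$, the upper bound gives $\sup_{x\ge j}|M(x)|/b(x)\to0$ as $j\to\infty$. If this event has positive probability, Egorov's theorem makes the convergence uniform on a subevent of positive probability. On that subevent $\omega(x)M(x)/b(x)\to0$ for some deterministic $\omega(x)\to\infty$, contrary to \eqref{eq:Harper}.
\end{proof}

\section{Proof of the lower bounds}\label{sec:lower}

\begin{proof}[Proof of Theorem~\ref{thm:main}: the cluster set]
Fix $\zeta\in\KK$ with $|\zeta|<1$, and choose $\eta>0$ with $(1+\eta)|\zeta|^2<1$. We shall prove that, as $N\to\infty$,
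\begin{equation}\label{eq:goal}
\min_{T\in\cJ_N\cap\mathbb Z}\Big|\frac{m(T)}{N^{1/4}}-\zeta\sqrt{2V/\nu}\Big|\longrightarrow0\quad\text{in probability}.
\end{equation}
Throughout, $n=N$, and ``with high probability'' means with probability $1-o(1)$.

\step1 \emph{The variances.}
Put $g=G_N[\Theta_N]$, $w=\sw(g)=w_N^\circ$ and $v_T=v_T(g)$. In the Rademacher model $\Theta_N$ is symmetric, so $g$ and $v_T$ are real. By Propositions~\ref{prop:regular} and~\ref{prop:V} and Corollary~\ref{cor:positive}, $\sqrt N\,w\to V$ in probability and, with high probability,
\begin{equation}\label{eq:wrange}
(\log N)^{-1}\le\sqrt N\,w\le\log N,\qquad \sw(G_N-g)\le N^{-0.51}.
\end{equation}
Together with \eqref{eq:local}, this bounds the integral of $\Pi_N|g|^2$ outside $[0,e^N\log^2N]$ by $3N^{-0.51}$. Also, $\kappa(g)\ll N^{-60}$. Proposition~\ref{prop:bracket} therefore gives, with high probability,
\begin{equation}\label{eq:flat}
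\sup_{T\in\cJ_N}|\Gamma_g(T)-w|\le2N^{-0.501},\quad
\|\Gamma_{G_N-g}\|_\infty\le N^{-0.505},\quad
\|X_{G_N-g}\|_\infty\le N^{0.249}.
\end{equation}
By \eqref{eq:bernstein}, every coordinate of every $v_T$ has modulus at most $y^{-1/2}N^5\max_{Y\le z'}\|\sT_{y,Y}g\|_2$. By Doob's inequality and \eqref{eq:hyperT}, this is at most $e^{-N}$ with high probability.

\step2 \emph{A dominating density with small Fourier coefficients.}
Define
\[
\rho^*=\rho_{k_0}+\sum_{k_0\le k<N}\1_{\Theta_k}(\rho_{k+1}-\rho_k).
\]
This is the density stopped at the first $k$ with $t\notin\Theta_k$. Hence $\rho^*\ge\1_{\Theta_N}\rho_N$, and $\int\rho^*\le N$ with high probability. For $y_k<p\le y_{k+1}$, put $h_p=\1_{\Theta_k}\rho_k\prod_{y_k<q<p}(1+\xi_q)$. Then
\[
\widehat{\rho^*}(d)-\widehat\rho_{k_0}(d)
=\sum_{y_{k_0}<p\le y_N}\frac{\sqrt p}{p+1}\Big(\varepsilon_p\widehat h_p(d+\log p)+\overline{\varepsilon_p}\,\widehat h_p(d-\log p)\Big).
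\]
The functions $\widehat h_p$ are predictable, belong to $\cB$, and form a martingale within each layer. By \eqref{eq:sample}, Doob's inequality and Plancherel's identity,
\[
\E\sup_d\sum_p\frac{|\widehat h_p(d\pm\log p)|^2}p\ll\sum_{k_0\le k<N}e^{-k}\,\E\int_{\Theta_k}\rho_k^2\ll N^{-59}.
\]
Apply Lemma~\ref{lem:exp}, with $\sigma=N^{-29}$ and $s=N$, to the first sum and to the conjugate of the second. With high probability, $|\widehat{\rho^*}(d)-\widehat\rho_{k_0}(d)|\le2N^{-28}$ for all integers $|d|\le e^{2N}$.

On $\cR_N$, the $2\pi$-periodization of $\rho_{k_0}$ is $O(N^{13}e^{k_0})$. By Parseval's identity, only $O(N^{82}e^{2k_0})$ integers $d$ have $|\widehat\rho_{k_0}(d)|>N^{-28}$. The interval $\cJ_N$ contains more than $e^N$ integers. A greedy selection thus yields a $\GG_N$-measurable set $\cS\subset\cJ_N\cap\mathbb Z$ such that, with high probability,
\begin{equation}\label{eq:S}
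|\cS|\ge e^{N-3k_0},\qquad \widehat{\rho^*}(0)\le N,\qquad
|\widehat{\rho^*}(T-T')|\le3N^{-28}\quad(T,T'\in\cS,\ T\ne T').
\end{equation}
In Steps~3 and~4 we condition on $\GG_N$ and assume \eqref{eq:wrange} and \eqref{eq:S}.

\step3 \emph{The covariances.}
We claim that, with high probability, every vector $u$ with $\|u\|\le1$ satisfies
\begin{equation}\label{eq:degree}
\#\{T\in\cS:|\langle u,v_T\rangle|>N^{-2}\}\le N^{24}.
\end{equation}
Divide $(\log z,\log z']$ into $K=N^{14}$ equal intervals $J_l$, with left endpoints $s_l$, and put $F_l=F_{y,\exp s_l}$. Define an operator $\mathsf A:L^2(\rho^*\dd t)\to\ell^2$ by
\[
(\mathsf A\varphi)_p=\frac1{2\pi\sqrt p}\int\varphi(t)\widehat g(t)F_l(t)\1_{\{|F_l(t)|\le N\}}\,p^{-it}\dd t,\qquad \log p\in J_l.
\]
Since $|\widehat g|^2\ll\rho^*\log y$, applying \eqref{eq:sample} to each $J_l$ gives $\|\mathsf A\|^2\ll KN^2$. So $\|\mathsf A\|\le N^9$.

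Let $e_T(t)=e^{itT}$. Without the indicators, $\mathsf Ae_T$ would be the vector $v_T'$ of Lemma~\ref{lem:freeze}, and that lemma gives $\E\sup_T\|v_T-v_T'\|^2\lsim N^{-7}w$. By \eqref{eq:hyper}, $\E|F_l(t)|^{24}\lsim1$. Hence \eqref{eq:sample} yields
\[
\E\sup_T\|v_T'-\mathsf Ae_T\|^2\ll\sum_l\int_{\Theta_N}\rho_N\,\E\big[|F_l|^2\1_{\{|F_l|>N\}}\big]\lsim N^{-8}.
\]
Thus $\sup_T\|v_T-\mathsf Ae_T\|\le N^{-3}$ with high probability. On this event, suppose that the set in \eqref{eq:degree} has $q$ elements. Summing over it with suitable unimodular coefficients $\omega_T$ and using \eqref{eq:S}, we get
\[
\frac q{2N^2}\le\Big\|\mathsf A\sum_T\omega_Te_T\Big\|\le N^9\big(qN+3q^2N^{-28}\big)^{1/2}.
\]
This forces $q\le8N^{23}$ and proves the claim.

\step4 \emph{The second moment.}
Consider the following conditions on vectors $u_T$, $T\in\cS$:
\begin{itemize}
\item[(i)] $\|u_T\|^2\le(1+\eta)w$ and $\max_p|u_{T,p}|\le e^{-N}$ for every $T$;
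\item[(ii)] for every $T$, at most $N^{24}$ points $T'\in\cS$ have $|\langle u_T,u_{T'}\rangle|>N^{-2}$.
\end{itemize}
By Steps~1 and~3, with high probability they hold for all truncations $u_T=(v_{T,p}\1_{\{p\le Y\}})_p$. Define $u_T$ from $v_T$ by replacing the coordinates with zero from the first prime $Y$ at which the truncations violate (i) or (ii). The new vectors are predictable and always satisfy (i) and (ii). With high probability they all coincide with the $v_T$.

For small $a\in\KK$, we have
\[
\chi(a):=\log\E e^{\re(\varepsilon_pa)}=\frac{|a|^2}{2\nu}+O(|a|^4),\qquad
\E\big[\varepsilon_pe^{\re(\varepsilon_pa)-\chi(a)}\big]=\frac{\overline a}\nu+O(|a|^2).
\]
Put $\lambda=\zeta\sqrt{2\nu N/w}$, so that $|\lambda|\lsim N^{3/4}$. For a bounded predictable vector $u$, the variable
\[
\mathcal E(u)=\exp\sum_p\big(\re(\overline\lambda\varepsilon_pu_p)-\chi(\overline\lambda u_p)\big)
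\]
has mean one. Define
\[
B_T=\Big\{\Big|\sum_p\varepsilon_pu_{T,p}-\frac\lambda\nu\|u_T\|^2\Big|\le1\Big\},\qquad
\Sigma=\frac1{|\cS|}\sum_{T\in\cS}\mathcal E(u_T)\1_{B_T}.
\]
Under the measure with density $\mathcal E(u_T)$, and given $\FF_{p-}$, the term $\varepsilon_pu_{T,p}$ has mean $\lambda|u_{T,p}|^2/\nu+O(|\lambda|^2|u_{T,p}|^3)$ and variance at most $|u_{T,p}|^2$. By (i) and Chebyshev's inequality, $B_T$ has probability $1-O(w)$ under this measure. Hence $\E\Sigma=1-o(1)$.

On $B_T$, for some $c=c(\zeta,\eta)>0$,
\[
\log\mathcal E(u_T)\le\frac{|\lambda|^2\|u_T\|^2}{2\nu}+|\lambda|+o(1)\le(1+\eta)|\zeta|^2N+o(N)\le(1-c)N.
\]
By (ii), the pairs with $|\langle u_T,u_{T'}\rangle|>N^{-2}$ therefore contribute at most $N^{24}e^{(1-c)N}\Sigma/|\cS|$ to $\Sigma^2$. By \eqref{eq:S}, this is $o(1)\Sigma$. For every other pair,
\[
\mathcal E(u_T)\mathcal E(u_{T'})
=\mathcal E(u_T+u_{T'})\exp\Big(\frac{|\lambda|^2}\nu\re\langle u_T,u_{T'}\rangle+o(1)\Big)
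\le(1+o(1))\,\mathcal E(u_T+u_{T'}).
\]
All these error terms have deterministic bounds. Thus $\E\Sigma^2\le1+o(1)$, and $\PP(\Sigma>0)\ge(\E\Sigma)^2/\E\Sigma^2\to1$.

\step5 \emph{Conclusion.}
With high probability, some $T\in\cS$ satisfies $|X_g(T)-\lambda\Gamma_g(T)/\nu|\le1$. By \eqref{eq:flat} and Proposition~\ref{prop:reduction}, at this point
\[
m(T)=\zeta\sqrt{2Nw/\nu}+o(N^{1/4}).
\]
This proves \eqref{eq:goal}. The convergence is almost sure along a subsequence, and $\log T\sim N$ on $\cJ_N$. Hence $\zeta\sqrt{2V/\nu}$ is almost surely a subsequential limit of $M(x)/b(x)$. Let $\zeta$ run over a countable dense set, and recall that cluster sets are closed. With Section~\ref{sec:upper}, this completes the proof.
\end{proof}

\section{The predictable quadratic variation}\label{sec:clock}

\begin{proof}[Proof of Theorem~\ref{thm:clock}]
\mbox{}
\step1
By \eqref{eq:flat}, Proposition~\ref{prop:reduction} and the triangle inequality in $\ell^2$,
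\begin{equation}\label{eq:Zprob}
\max_{T\in\cT\cap\cJ_N}|Z(e^T)-V|\longrightarrow0\quad\text{in probability}.
\end{equation}
The intervals $\cJ_N$ cover all large real numbers, so Lemma~\ref{lem:interp} gives $Z(x)\to V$ in probability. For each $\zeta$ in a countable dense subset of $(-1,1)$, choose a subsequence along which \eqref{eq:goal} and \eqref{eq:Zprob} both hold almost surely. This proves the assertion about the pair $(M(x)/b(x),Z(x))$. In particular, $\liminf Z(x)\le V$.

\step2
Let $N$ run through the powers of $2$. Almost surely, for large $N$, the conclusions of Propositions~\ref{prop:regular}, \ref{prop:V} and~\ref{prop:reduction} hold, and so does \eqref{eq:maxw}. For $N\le n\le2N$, put $g=G_n[\Theta_n]$ and $h=2G_n-g$. Then
\[
\Gamma_{G_n}(T)\ge\Gamma_{G_n}(T)-\Gamma_{G_n-g}(T)=\re\langle v_T(g),v_T(h)\rangle.
\]
On the $\GG_n$-measurable event that $w_n\le N^{-1/2}(\log N)^3$ and $\inf_\Theta S_n\ge-3\log N$, we have $\sw(h)\le4w_n$, $\kappa(g)\ll N^{-60}$ and $\kappa(h)\ll N^3$. The exceptional probability in Proposition~\ref{prop:bracket}(b) is then $O(N^{-2})$, which is summable over $n$ and $N$. By Proposition~\ref{prop:bracket}(a) and \eqref{eq:local}, almost surely, for all large $N$, all $N\le n\le2N$ and all $T\in\cJ_n$,
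\[
\Gamma_{G_n}(T)\ge w_n-(w_n-w_n^\circ)-2N^{-0.501}=\frac{V+o(1)}{\sqrt n}.
\]
These intervals again cover all large $T$, and $\log T\sim n$ on $\cJ_n$. Proposition~\ref{prop:reduction} and Lemma~\ref{lem:interp} now give $\liminf Z(x)\ge V$.
\end{proof}

\appendix

\section{The densities: proofs of Propositions~\ref{prop:regular} and~\ref{prop:V}}\label{app:V}

\begin{proof}[Proof of Proposition~\ref{prop:regular}]
Write $g=\widetilde g_{y_k}$. Orthogonality gives $\E|\widehat g(t)|^2\ll e^k/(1+t^2)$ and $\E\|g_{y_k}-g\|_2^2\ll e^k/y_*$. Together with Lemma~\ref{lem:rankin}, this shows that
\[
\Pi_k\|g-G_k\|_2^2,\qquad \Pi_k\|g_{y_k}-G_k\|_2^2,\qquad
\Pi_k\int_{e^k\log^2N}^\infty(1+u^2e^{-2k})|g(u)|^2\dd u
\]
have expectations $O(N^{-10})$. By Cauchy--Schwarz, $\E|W_k-w_k|\ll N^{-5}$. Let $\cR_N$ be the event that, for all $k_*\le k\le2N$, the three displayed quantities are at most $N^{-5}$, $|W_k-w_k|\le N^{-2}$, and $w_k\le N^2$. Markov's inequality and the maximal inequality for $(w_k)$ give $\PP(\cR_N^c)\ll N^{-2}$. As $g$ vanishes on $(-\infty,0)$, \eqref{eq:local} holds on $\cR_N$.

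For $I\in\mathcal I_k$, we have $\sup_I|\widehat g|^2\le2e^k\int_I|\widehat g|^2+2e^{-k}\int_I|(\widehat g)'|^2$. Summing over $I$ gives
\[
\sum_I\sup_I\rho_k\le2e^k\,\Pi_k\int(1+u^2e^{-2k})|g(u)|^2\dd u.
\]
Splitting the integral at $e^k\log^2N$ proves the first part of \eqref{eq:barrier}. The second part follows because $w_k\le N^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:V}]
For $k\ge k_*$, the set where $S_k>2k$ carries $\rho_k$-mass at most $2N^{10}e^{-k}\ll N^{-10}$. We use this in Steps~1 and~2.

\step1
On $\cR_N$ all the walks stay above $-3\log N$. By \eqref{eq:tilt} and Lemma~\ref{lem:walk}, applied between $k_*$ and $k_0$,
\[
\E[w_{k_0}\1_{\cR_N}]\ll\frac{k_*}{\sqrt{k_0}}\,\E w_{k_*}+N^{-10}\lsim N^{-1/8}.
\]
Hence the event $\mathcal H=\{w_{k_0}\le N^{-1/16}\}\in\GG_{k_0}$ satisfies $\PP(\mathcal H^c)\lsim N^{-1/16}$.

\step2
For $N\le n\le2N$ and $|a|\le61\log N$, let $w_n(a)$ be the integral of $\rho_n$ over the set where $\min_{k_0\le k\le n}S_k\ge a$. Put
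\[
D=\frac1{\sqrt\pi}\int_{S_{k_0}\le2k_0}S_{k_0}^+\rho_{k_0}.
\]
For $s\le3k_0$ and $j=k_0$, the probability in Lemma~\ref{lem:walk} equals $(s^++O(\log N))/\sqrt{\pi n}$. By \eqref{eq:tilt}, on $\mathcal H$,
\begin{equation}\label{eq:mean}
\sqrt n\,\E[w_n(a)\mid\GG_{k_0}]=D+O(N^{-1/16}\log N).
\end{equation}
The main term depends on neither $n$ nor $a$.

\step3
Let $|a-60\log N|\le1$. Take a smooth $\phi:\RR\to[0,1]$ that vanishes on $(-\infty,a]$, equals $1$ on $[a+1,\infty)$, and has $\phi',\phi''=O(1)$. Put $\Xi=\int\rho_n\prod_{k=k_0}^n\phi(S_k)$, so that $w_n(a+1)\le\Xi\le w_n(a)$. For $k_0<k\le n$, \eqref{eq:tilt} gives
\[
\E[\Xi\mid\GG_k]=\int_\Theta\rho_{k-1}\prod_{i=k_0}^{k-1}\phi(S_i)\cdot e^{\Lambda_k}\,\phi_k(t,S_{k-1}+1-\Lambda_k)\dd t,
\]
where $\phi_k(t,s)=\E_t\prod_{i=k}^n\phi(s+S_i(t)-S_k(t))$. This function and its first two derivatives in $s$ are $O(N^2)$. Apply Lemma~\ref{lem:variance} conditionally on $\GG_{k-1}$, with $h=CN^2\rho_{k-1}\phi(S_{k-1})$. The conditional variance of $\E[\Xi\mid\GG_k]$ is $O(N^{-56}w_{k-1})$. Summing over $k$, we get $\E|\Xi-\E[\Xi\mid\GG_{k_0}]|^2\ll N^{-55}$.

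The variable $w_n^\circ=w_n(60\log N)$ lies between two variables of the form $\Xi$. By \eqref{eq:mean}, Chebyshev's inequality and a union bound, outside an event of probability $\lsim N^{-1/16}$,
\begin{equation}\label{eq:goodD}
\max_{N\le n\le2N}|\sqrt n\,w_n^\circ-D|\le N^{-1/32}.
\end{equation}

\step4
Fix $n\in[N,2N]$. The difference $w_n(-3\log N)-w_n^\circ$ is nonnegative, and by \eqref{eq:mean} its conditional mean on $\mathcal H$ is $\lsim N^{-1/2-1/16}$. On $\cR_N$ we have $w_n(-3\log N)=w_n=W_n+O(N^{-2})$. Markov's inequality and \eqref{eq:goodD} give
\begin{equation}\label{eq:WD}
\PP\big(|\sqrt n\,W_n-D|>3N^{-1/32}\big)\ll N^{-1/40}.
\end{equation}
Therefore $\PP(|\sqrt n\,W_n-\sqrt N\,W_N|>6N^{-1/32})\ll N^{-1/40}$. It follows that $2^{j/2}W_{2^j}$ converges almost surely to a finite limit $V$. Summing the geometric errors gives $\PP(|\sqrt N\,W_N-V|>CN^{-1/32})\ll N^{-1/40}$ for every $N$. Combining this with \eqref{eq:goodD} and with \eqref{eq:WD} for $n=N$ proves the proposition.
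\end{proof}

\section{Interpolation: proofs of Lemma~\ref{lem:interp} and Proposition~\ref{prop:reduction}}\label{app:reduction}

\begin{proof}[Proof of Lemma~\ref{lem:interp}]
For integers $0\le u<v\le2x_i$, \eqref{eq:hyper} and H\"older's inequality give
\[
\E|M(v)-M(u)|^4\le\Big(\sum_{u<n\le v}d_3(n)\Big)^2\ll(v-u)^{4/3}x_i^{2/3}T_i^{18},
\]
since $\sum_{n\le x}d_3(n)^3\ll x(\log x)^{26}$. In the Rademacher model, apply \eqref{eq:hyper} to each coordinate of $a(x)=(a_p(x))_p$ and then Minkowski's inequality. This gives the same bound for $\E\|a(v)-a(u)\|^4$. As $4/3>1$, dyadic subdivision extends both bounds to the maximum over $[u,v]$. Now $x_{i+1}-x_i\asymp x_iT_i^{-99}$. So either maximal increment on $[x_i,x_{i+1}]$ exceeds $\sqrt{x_i}/T_i$ with probability $O(T_i^{-132+18+4})=O(i^{-1.1})$. Apply the Borel--Cantelli lemma, and note that $\sqrt{Q(x)}=\|a(x)\|$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:reduction}]
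Put $R=e^{N^2}\le\sqrt{y_*}$ and $\mathsf Mh(T)=R\int_T^{T+1/R}h$. Then $|\mathsf Mh|^2\ll k_R*|h|^2$. Fix $n$ and $T\in\cJ_n$. We have $m(T)=g_{z'}(T)$ and
\[
\widetilde g_{z'}-X_{G_n}=g_{y_*}+\sum_{y_*<p\le z'}\frac{\varepsilon_p}{\sqrt p}\,h_p(\cdot-\log p),\qquad
h_p=\begin{cases}\widetilde g_{p-},&p\le z,\\ \widetilde g_{p-}[\RR\setminus\Theta],&p>z.\end{cases}
\]
For $0\le v\le1/R$, the variables
\[
g_{z'}(T)-\widetilde g_{z'}(T+v),\qquad X_{G_n}(T)-X_{G_n}(T+v),\qquad g_{y_*}(T+v)
\]
have second moments $O(1/R)$. For the first, orthogonality gives $O(v+e^{-T}+1/y_*)$. For the second, use \eqref{eq:bernstein} and $\E\|X_{G_n}\|_2^2\ll e^{3N}$. For the third, use Lemma~\ref{lem:rankin}. Averaging over $v$, we obtain
\begin{equation}\label{eq:error}
m(T)-X_{G_n}(T)=\sum_{y_*<p\le z'}\frac{\varepsilon_p}{\sqrt p}\,\mathsf Mh_p(T-\log p)+\Xi_{n,T},\qquad \E|\Xi_{n,T}|^2\ll1/R.
\end{equation}

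If $p\le z$, then $T-\log p\ge e^{n+2L}/2$. Apply \eqref{eq:kernel} and Doob's inequality in each layer $(y_{k-1},y_k]$. This gives
\begin{align*}
\E\sup_{T\in\cJ_n}\sum_p\frac{|\mathsf Mh_p(T-\log p)|^2}p
&\ll\sum_{k_*<k\le n+L}e^{-k}\,\E\int_{e^{n+2L}/2}^\infty|\widetilde g_{y_k}|^2
+\sum_{n+L<k\le n+3L}e^{-k}\,\E\|\widetilde g_{y_k}-G_k\|_2^2\\
&\ll N\exp(-e^L/2)+LN^{-10}\ll N^{-9}.
\end{align*}
With probability $1-O(N^{-6})$, the supremum is at most $N^{-2}$ for every $n$. There are at most $e^{301N}$ pairs $(n,T)$ with $T\in\cT\cap\cJ_n$. Lemma~\ref{lem:exp} with $\sigma=1/N$ and $s=N$, Markov's inequality for $\Xi_{n,T}$, and a union bound prove the first assertion.

In the Rademacher model, every function $\Xi$ of finitely many signs has a unique representation $\E\Xi+\sum_p\varepsilon_pc_p(\Xi)$ with predictable coefficients. The vector $c(\Xi)$ is linear in $\Xi$, and $\E\|c(\Xi)\|^2\le\E|\Xi|^2$. Hence, with probability $1-O(N^{-2})$, $\|c(\Xi_{n,T})\|\le1/N$ for all the pairs $(n,T)$. Since $\|c(m(T))\|^2=e^{-T}Q(e^T)$ and $c(X_{G_n}(T))=v_T(G_n)$, the second assertion follows from \eqref{eq:error}.
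\end{proof}

\section{Quadratic variations: proof of Proposition~\ref{prop:bracket}}\label{app:bracket}

Fix $N\le n\le2N$ and an integer $1\le K\le N^{14}$. Divide $(\log z,\log z']$ into $K$ intervals $J_l=(s_l,s_l+\Delta]$ of equal length; then $\Delta\ge1$. For $g\in\cB$, put $g^{l}=\sT_{y,\exp s_l}\,g$ and
\[
v_T'(g)_p=p^{-1/2}g^{l}(T-\log p),\qquad \log p\in J_l.
\]

\begin{lemma}\label{lem:freeze}
For deterministic $g\in\cB$ and every fixed integer $r\ge2$,
\[
\nm{\sup_{T\in\RR}\|v_T(g)-v_T'(g)\|^2}{r}\lsim K^{-1/2}\sw(g).
\]
\end{lemma}

\begin{proof}
Put $\varpi(v)=(1+|v|/\Delta)^{-2}$ and $\delta_l(u)=\max_{\log Y\in J_l}|\sT_{y,Y}g(u)-g^l(u)|$. We have $\sum_{\log p\in J_l}1/p\ll\Delta/\log y\lsim1/K$. With $R=N^{10}$,
\[
\sum_{\log p\in J_l}\frac{k_R(v-\log p)}p\ll\frac{\varpi(v-s_l)}{\log y}.
\]
For $|v-s_l|\le2\Delta$ this is \eqref{eq:kernel}, and otherwise it follows from the decay of $k_R$. So for $i\in\mathbb Z$ and $|T-i\Delta|\le\Delta$, Lemma~\ref{lem:sample} gives
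\[
\|v_T(g)-v_T'(g)\|^2\ll D_i:=\frac1{\log y}\sum_l\int\varpi(i\Delta-s_l-u)\,\delta_l(u)^2\dd u.
\]
Let $a$ run over the squarefree products of primes in $(y,z']$, so that $\sum_ad_{2r-1}(a)/a\lsim1$. By Doob's inequality and \eqref{eq:hyper},
\[
\nm{\delta_l(u)}{2r}^2\ll_r\sum_{\log p\in J_l}\frac1p\sum_a\frac{d_{2r-1}(a)}a|g(u-\log p-\log a)|^2.
\]
Minkowski's inequality therefore yields
\[
\nm{D_i}{r}\lsim\frac1{K\log y}\sum_a\frac{d_{2r-1}(a)}a\int|g(u)|^2\sum_l\varpi(i\Delta-2s_l-\log a-u)\dd u.
\]
The sum over $l$ is $O(1)$, and its sum over $i$ is $O(K)$. Hence $\nm{D_i}{r}\lsim\sw(g)/K$ for each $i$, and $\sum_i\nm{D_i}{r}\lsim\sw(g)$. Thus $\E\sup_iD_i^r\le\sum_i\E D_i^r\lsim K^{1-r}\sw(g)^r$, which suffices.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:bracket}]
\mbox{}
\step1 \emph{Proof of (a).}
By orthogonality, $\E\Gamma_g(T)=\sum_aa^{-1}|g(T-\log a)|^2$, where $a$ is squarefree, has no prime factor up to $y$, and satisfies $z<P(a)\le z'$. All these $a$ exceed $z$. Lemma~\ref{lem:rough}, with $u=e^L\ge\log^2N$, gives the upper bound.

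For the lower bound, apply the same lemma with $J=[T-e^n\log^2N,T]\subset[T/2,T]$. The condition $P(a)\le z'$ is then automatic, and we must remove the terms with $P(a)\le z$. Write such an $a$ as $pa'$, where $y<p\le z$ and $\log a'\ge(e^L/2-1)\log z$. Sum over $p$ by \eqref{eq:sample}, and over $a'$ by Rankin's method. These terms contribute
\[
\ll\sw(g)\exp(-e^L/2)\prod_{y<p\le z}(1+e/p)\ll N^{-10}.
\]

\step2 \emph{Proof of (c).}
Lemma~\ref{lem:crude}, with $k=3L$ and $r=500$, gives $\PP(\|\Gamma_g\|_\infty>N^{-0.505})\lsim N^{-2.5}$. Apply Lemma~\ref{lem:sup} with $\eta=1/2$, $\sigma^2=N^{-0.505}$ and $s=4\sqrt N$. The prefactor is $O(e^{3N})$, the exponential is at most $e^{-4N}$, and $s\sigma\le N^{0.249}$.

\step3 \emph{Reduction of (b) to finitely many integrals.}
Take $K=\lceil N^{1/100}\rceil$ and $r=2000$. Call a random variable \emph{small} if its $L^r(\PP)$ norm is $\lsim K^{-1/4}N^{-1/2}$. A small variable has mean $o(N^{-0.501})$, and exceeds a fixed positive multiple of $N^{-0.501}$ with probability $O(N^{-2})$.

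By Lemmas~\ref{lem:crude} and~\ref{lem:freeze}, replacing $v_T$ by $v_T'$ in $C(T)$ causes an error whose supremum over $T$ is small. By \eqref{eq:pnt} and \eqref{eq:bernstein}, the resulting sum differs from
\[
C'(T)=\sum_l\int_{J_l}g^l(T-s)\overline{h^l(T-s)}\,\frac{\dd s}s
\]
by $O(N^{20}e^{-c\sqrt{\log y}}\sum_l\|g^l\|_2\|h^l\|_2)$. This is small by \eqref{eq:hyperT}. Put $B_{l,a}=\int_{-\infty}^ag^l\overline{h^l}$. Integration by parts gives
\[
\sup_T|C'(T)-\E C'(T)|\le\frac2{\log y}\sum_l\sup_a|B_{l,a}-\E B_{l,a}|.
\]

For each $l$, the function $u\mapsto\nm{g^l(u)}{2r}^2$ has integral $\lsim\|g\|_2^2$, by \eqref{eq:hyperT}. Choose points $-\infty=a_0<\dots<a_{K^5}=\infty$, depending on $l$, that divide this integral equally. By Minkowski's inequality,
\[
\nm{\max_i\textstyle\int_{a_{i-1}}^{a_i}|g^l|^2}{r}\lsim K^{5/r-5}\|g\|_2^2\le K^{-5/2}\|g\|_2^2.
\]
By Cauchy--Schwarz, the largest oscillation of $a\mapsto B_{l,a}$ on these intervals has $L^r(\PP)$ norm $\lsim K^{-5/4}\|g\|_2\|h\|_2$. After summation over $l$ and division by $\log y$, it is small. Thus, up to a small variable, $\sup_T|C(T)-\E C(T)|$ is at most
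\begin{equation}\label{eq:finite}
\frac2{\log y}\sum_{l}\sum_i|B_{l,a_i}-\E B_{l,a_i}|.
\end{equation}

\step4 \emph{The variance of one integral.}
Replacing $\varepsilon_p$ by an independent copy $\varepsilon_p'$, where $y<p\le e^{s_l}$, multiplies the Fourier transforms of $g^l$ and $h^l$ by $1+(\varepsilon_p'-\varepsilon_p)p^{-1/2-it}+O(1/p)$. Hence it changes $B_{l,a}$ by at most
\[
2p^{-1/2}\big(|A_1(\log p)|+|A_2(\log p)|\big)+O\big(p^{-1}\|g^l\|_2\|h^l\|_2\big).
\]
Here $A_1(s)=\int_{-\infty}^ag^l(u)\overline{h^l(u-s)}\dd u$, and $A_2$ is obtained by exchanging $g$ and $h$. The transform of $A_1$ is the product of the transform of $\1_{(-\infty,a]}g^l$ and the conjugate of $\widehat{h^l}$. So $A_1\in\cB$. The Hilbert transform is bounded on $L^4(\RR)$, by M.~Riesz's theorem, and therefore $\|A_1\|_2\ll\|\widehat{g^l}\|_4\|\widehat{h^l}\|_4$ uniformly in $a$. The same holds for $A_2$.

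Also, $\|g^l\|_2^2\ll N^5\|\widehat{g^l}\|_4^2$, and $\E\|\widehat{g^l}\|_4^4\lsim\|\widehat g\|_4^4$ by \eqref{eq:hyper}; likewise for $h$. The Efron--Stein inequality and \eqref{eq:sample} now give
\[
\E|B_{l,a}-\E B_{l,a}|^2\lsim\frac{\|\widehat g\|_4^2\|\widehat h\|_4^2}{\log y}=(\log y)^2\sqrt{\kappa(g)\kappa(h)}.
\]
The second moment of \eqref{eq:finite} is thus $\lsim K^{12}\sqrt{\kappa(g)\kappa(h)}$. Since $K^{12}N^{1.002}\ll N^{1.122}$, Chebyshev's inequality proves (b).
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AS} E.~A\"id\'ekon and Z.~Shi, The Seneta--Heyde scaling for the branching random walk. \emph{Ann. Probab.} \textbf{42} (2014), 959--993.

\bibitem{AH} L.-P.~Arguin and J.~Hamdan, On the Fourier coefficients of critical Gaussian multiplicative chaos. arXiv:2510.24424.

\bibitem{Bloom} T.~F.~Bloom, Erd\H os Problem 520. \url{https://www.erdosproblems.com/520}.

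\bibitem{Bonami} A.~Bonami, \'Etude des coefficients de Fourier des fonctions de $L^p(G)$. \emph{Ann. Inst. Fourier} \textbf{20} (1970), 335--402.

\bibitem{BLM} S.~Boucheron, G.~Lugosi and P.~Massart, \emph{Concentration Inequalities}. Oxford University Press, 2013.

\bibitem{BM} P.~Boutaud and P.~Maillard, A revisited proof of the Seneta--Heyde norming for branching random walks under optimal assumptions. \emph{Electron. J. Probab.} \textbf{24} (2019), Paper No.~99.

\bibitem{BI} D.~Buraczewski and A.~Iksanov, A self-normalized law of the iterated logarithm for Rademacher random multiplicative functions. arXiv:2610.40605.

\bibitem{CCFG} Y.~Cai, B.~Chen, X.~Fang and F.~Guo, Critical Gaussian multiplicative chaos on the circle is Rajchman. arXiv:2608.28328.

\bibitem{Caich} R.~Caich, Almost sure upper bound for random multiplicative functions. arXiv:2304.00943.

\bibitem{CGS} L.~H.~Y.~Chen, L.~Goldstein and Q.-M.~Shao, \emph{Normal Approximation by Stein's Method}. Springer, 2011.

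\bibitem{DPC} B.~Durkan and A.~Pearce-Crump, A sharp almost sure upper bound for partial sums of random multiplicative functions. arXiv:2607.29429.

\bibitem{GW} O.~Gorodetsky and M.~D.~Wong, On the limiting distribution of sums of random multiplicative functions. arXiv:2508.12956.

\bibitem{HR} H.~Halberstam and H.-E.~Richert, \emph{Sieve Methods}. Academic Press, 1974.

\bibitem{HarperLimit} A.~J.~Harper, On the limit distributions of some sums of a random multiplicative function. \emph{J. Reine Angew. Math.} \textbf{678} (2013), 95--124.

\bibitem{HarperLow} A.~J.~Harper, Moments of random multiplicative functions, I: Low moments, better than squareroot cancellation, and critical multiplicative chaos. \emph{Forum Math. Pi} \textbf{8} (2020), e1.

\bibitem{HarperLarge} A.~J.~Harper, Almost sure large fluctuations of random multiplicative functions. \emph{Int. Math. Res. Not.} (2023), 2095--2138.

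\bibitem{Hu} Y.~Hu, The almost sure limits of the minimal position and the additive martingale in a branching random walk. arXiv:1211.5309.

\bibitem{LTW} Y.-K.~Lau, G.~Tenenbaum and J.~Wu, On mean values of random multiplicative functions. \emph{Proc. Amer. Math. Soc.} \textbf{141} (2013), 409--420; corrected version, 2021.

\bibitem{MV} H.~L.~Montgomery and R.~C.~Vaughan, \emph{Multiplicative Number Theory I: Classical Theory}. Cambridge University Press, 2007.

\bibitem{Verreault} W.~Verreault, Almost sure upper bound for sums of random multiplicative functions and critical chaos. arXiv:2608.21354.

\bibitem{Wintner} A.~Wintner, Random factorizations and Riemann's hypothesis. \emph{Duke Math. J.} \textbf{11} (1944), 267--275.

\bibitem{Wong} M.~D.~Wong, Power variations of critical Gaussian multiplicative chaos and their spectral applications. arXiv:2609.35681.

\end{thebibliography}
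\end{document}
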